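\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\inv}[1]{\overline{#1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sums}{\sideset{}{^*}\sum}

\title[Small solutions below the exponent $2/3$]{Solutions of $x_1^2+x_2^2\pm x_3^2=n^2$ with small $x_1$:\\ below the exponent $2/3$}
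\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We count, with a smooth weight, the integral points with $|x_1|\ll M$ on the sphere $x_1^2+x_2^2+x_3^2=n^2$ ($n$ odd) and on the hyperboloid $x_1^2+x_2^2-x_3^2=n^2$ ($x_1\equiv n\bmod 2$). For problems of this kind the spectral method stops at $M=n^{2/3+\varepsilon}$, even with the Ramanujan bound. We obtain asymptotic formulae with a power saving for $M\ge n^{2/3-\delta}$, where $\delta>0$ is absolute, without averaging over $n$ and without any hypothesis. In particular, every large odd square $D$ has a primitive representation $D=x_1^2+x_2^2+x_3^2$ with $0<x_1\le D^{1/3-\delta/4}$. This goes below the exponent $1/3$ that is known in Linnik's microsquare problem under the Lindel\"of hypothesis. The proof uses the circle method with moduli that are products of two primes. The dual sum splits into small matrices of Kloosterman fractions, whose norms are bounded by a fourth moment.
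\end{abstract}
\maketitle

\section{Introduction}
How small can one coordinate of an integral solution of
\begin{equation}\label{eqD}
x_1^2+x_2^2\pm x_3^2=D
\end{equation}
be? For the sphere, Linnik conjectured that $O(D^\varepsilon)$ is possible whenever $D\not\equiv0,4,7\bmod 8$. For the hyperboloid, Friedlander and Iwaniec \cite{FrIw} counted the solutions with $x_3$ of size $M\ge D^{1/2-1/1332}$, for square-free $D\equiv5\bmod8$. The exponent $4/9$ has since been reached by Humphries and Radziwi{\l}{\l} \cite{HR} on the sphere, for square-free $D\equiv3\bmod 8$, and by Baier \cite{BSp} on the hyperboloid. Under the generalised Lindel\"of hypothesis, \cite{HR} obtains $D^{1/3+\varepsilon}$.

When $D=n^2$, Hecke eigenvalues replace the $L$-values, and $D^{1/3}=n^{2/3}$ is again the limit of the known methods.
\begin{itemize}
\item On the sphere, Burrin and Gr\"obner \cite[Theorem~1.12]{BG} deduced from Deligne's bound that, for odd $n$, there is a primitive solution with one coordinate $O(n^{2/3+\varepsilon})$.
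\item On the hyperboloid with small $x_3$, Baier \cite{B24,B26} reached $M\ge n^{5/6+\varepsilon}$ with Weil's bound, and then $M\ge n^{71/96+\varepsilon}$ spectrally \cite{BSp}. The Ramanujan conjecture would give $n^{2/3+\varepsilon}$. So would the square-root cancellation in sums of Kloosterman sums discussed at the end of \cite{B26}.
\end{itemize}
We pass this limit on both quadrics, with $x_1$ as the small coordinate. Write $r(N)$, $r_3(N)$, $r_4(N)$ for the numbers of representations of $N$ by two, three and four squares, $\tau$ for the divisor function, $\sigma_z(N)=\sum_{d\mid N}d^z$, and $\chi$ for the odd character modulo $4$.

\begin{theorem}\label{mainthm}
There is an absolute constant $\delta>0$ with the following property. Let $\Phi:\R\to\C$ be smooth and supported in $[-2,2]$, and let $n^{2/3-\delta}\le M\le n/8$.
\begin{enumerate}[label=(\alph*)]
\item If $n$ is odd, then
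\[
\sum_{x_1^2+x_2^2+x_3^2=n^2}\Phi\Big(\frac{x_1}M\Big)=\frac{r_3(n^2)}{2n}\int_\R\Phi\Big(\frac xM\Big)\dd x+O\big(Mn^{-\delta}\big).
\]
\item For every $n$,
\[
\sum_{\substack{x_1^2+x_2^2-x_3^2=n^2\\ x_1\equiv n\bmod 2}}\Phi\Big(\frac{x_1}M\Big)=\int_\R\Phi\Big(\frac xM\Big)\fS_n(x)\dd x+O\big(Mn^{-\delta}\big),
\]
where, with $g_n(z)=\sum_{c\mid n}\mu(c)c^{-1-z}\sigma_{-1-2z}(n/c)$,
\[
\fS_n(x)=\frac{\partial^2}{\partial s\,\partial t}\bigg|_{s=t=0}\Big(e^{2\gamma}\,\frac{n+x}2\Big)^s\Big(e^{2\gamma}\,\frac{n-x}2\Big)^t\frac{g_n(s+t)}{\zeta(2+2s+2t)}.
\]
\end{enumerate}
The implied constants depend only on $\Phi$.
\end{theorem}

\begin{corollary}[Linnik's problem for squares]\label{cor1}
For every sufficiently large odd $n$, the equation $x_1^2+x_2^2+x_3^2=n^2$ has $\gg n^{2/3-\delta/2}/\log\log n$ primitive solutions with $0<x_1\le n^{2/3-\delta/2}$.
\end{corollary}
\begin{proof}
Let $M=n^{2/3-\delta/2}$, and let $\Phi\neq0$ take values in $[0,1]$ and be supported in $[\frac12,1]$. Detect primitivity by a M\"obius sum over $d\mid n$. For $d\le n^{\delta/2}$ apply Theorem~\ref{mainthm}(a) to $n/d$ and $M/d$. For larger $d$, both the count and its main term are $\ll(M/d+1)n^\varepsilon$. By Hurwitz's formula
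\begin{equation}\label{hurwitz}
r_3(n^2)=6\sum_{c\mid n}\mu(c)\chi(c)\sigma_1(n/c)\qquad(n\text{ odd}),
\end{equation}
the weighted number of primitive solutions is
\[
3\prod_{p\mid n}\Big(1-\frac{\chi(p)}p\Big)\int_\R\Phi\Big(\frac xM\Big)\dd x+O\big(Mn^{-\delta/3}\big).\qedhere
\]
\end{proof}

The solutions in (b) correspond to the binary quadratic forms of discriminant $n^2$, with $x_1$ as middle coefficient. As in \cite{B26}, the leading term does not see the factorisation of $n$.

\begin{corollary}\label{cor2}
The sum in Theorem~\ref{mainthm}(b) equals
\[
\frac6{\pi^2}(\log n)^2\int_\R\Phi\Big(\frac xM\Big)\dd x+O(M\log n\log\log n).
\]
\end{corollary}
\begin{proof}
We have
\[
g_n(z)=\prod_{p^a\parallel n}\Big(1+(p^{-1-2z}-p^{-1-z})\sum_{0\le i<a}p^{-i(1+2z)}\Big).
\]
Hence $g_n(0)=1$, and $(\log g_n)^{(j)}(0)\ll\sum_{p\mid n}(\log p)^j/p\ll(\log\log n)^j$ for $j=1,2$.
\end{proof}

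Theorem~\ref{mainthm} comes from a binary additive problem in a short interval. For $|x|<N/2$ put $\fS_{r,N}(x)=r_4(N)/N$ and
\[
\fS_{\tau,N}(x)=\sum_{q\ge1}\frac{c_q(N)}{q^2}\Big(\log\frac{N/2+x}{q^2}+2\gamma\Big)\Big(\log\frac{N/2-x}{q^2}+2\gamma\Big),
\]
where $c_q$ is the Ramanujan sum.

\begin{theorem}\label{binary}
There is an absolute constant $\delta_0>0$ with the following property. Let $\lambda=\tau$, or let $\lambda=r$ and $N\equiv2\bmod4$. For $\Phi$ as above and $N^{2/3-\delta_0}\le M\le N/16$,
\[
\sum_m\lambda(m)\lambda(N-m)\,\Phi\Big(\frac{m-N/2}M\Big)=\int_\R\Phi\Big(\frac xM\Big)\fS_{\lambda,N}(x)\dd x+O\big(MN^{-\delta_0}\big).
\]
\end{theorem}

\begin{remark}[Scope]
The constant $\delta$ is effective but very small. The proof needs the factorisation $n^2-x^2=(n+x)(n-x)$ over $\Z$. It therefore does \emph{not} improve the range of \cite{BSp} for small $x_3$ on the hyperboloid, and it says nothing about non-square $D$; see Section~\ref{sec:rem}.
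\end{remark}

\begin{remark}[Earlier ideas used]
The circle method with a free choice of moduli is Jutila's \cite{Ju}. Munshi \cite{Mu} applied it to shifted convolutions with factorable moduli, and Xi \cite{Xi} combined this with the $q$-analogue of van der Corput's method, which goes back to Heath-Brown \cite{HB}. The count in Lemma~\ref{mean} is a simple first spacing problem in the sense of Bombieri and Iwaniec \cite{BI}. Bounding a matrix norm by the trace of a power is classical; for a recent use with exponential sums see Guth and Maynard \cite{GM}. Our contribution is to combine these tools with a localisation of the dual sum, in the fraction and in the modulus at once (Section~\ref{sec:err}).
\end{remark}

\subsection*{Plan of the proof}
\begin{enumerate}[leftmargin=*]
\item \emph{Algebraic reduction} (Section~\ref{sec:alg}). The Hecke relations reduce Theorem~\ref{mainthm} to Theorem~\ref{binary}.
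\item \emph{The main term} (Section~\ref{sec:main}). The low frequencies of the weight are handled by known results for long intervals. What remains is an oscillating sum without main term.
\item \emph{The circle method} (Section~\ref{sec:circle}). Voronoi summation turns this sum into a sum, over fractions $b/q$, of $e(h\inv b/q)$ times a product of two exponential sums. Cauchy's inequality just fails here, so essentially any power saving suffices.
\item \emph{Estimation} (Section~\ref{sec:err}). On a small box of about $UV$ fractions, each of the two exponential sums has only about $U$ degrees of freedom. The Kloosterman fractions on the box behave like $UV$ independent signs, and so cannot correlate with the product.
\end{enumerate}

\section{Notation and tools}\label{sec:not}
As usual $e(x)=e^{2\pi ix}$ and $\hat f(\xi)=\int f(x)e(-x\xi)\dd x$. A star restricts a sum to reduced residues, and $\inv b$ is the inverse of $b$ modulo the denominator in question. Fix a smooth even $W:\R\to[0,1]$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Implied constants may depend on $\Phi,W,\delta_0$ and $\varepsilon$. We take $N$ large, and call a quantity \emph{negligible} if it is $O_A(N^{-A})$ for all $A$. Put
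\[
Z=N^{\delta_0},\qquad\text{and write}\quad A\lessapprox B\quad\text{for}\quad A\ll Z^CB\ \text{ with $C$ absolute}.
\]
The exponents $C$ never depend on $\delta_0$, and only finitely many occur. We choose $\delta_0$ last, so small that $(C+4)\delta_0\le10^{-5}$ for each of them. Logarithms and divisor functions are $\lessapprox1$.

We use the large sieve \cite[Theorem~7.7]{IK}: if the points $\theta_i$ are $\Delta$-spaced modulo $1$ and $I$ consists of $|I|$ consecutive integers, then
\begin{equation}\label{ls}
\sum_i\Big|\sum_{m\in I}a_me(m\theta_i)\Big|^2\le(|I|+\Delta^{-1})\sum_{m\in I}|a_m|^2 .
\end{equation}
We also use Weil's bound \cite{We}: if $f(X)=\sum_za_z/(X+z)\in\F_p(X)$ has at least one and at most $128$ poles, then
\begin{equation}\label{weil}
\sum_{b\in\F_p,\ f(b)\ne\infty}e\big(f(b)/p\big)\ll p^{1/2}.
\end{equation}

\begin{lemma}[Voronoi summation]\label{voronoi}
Let $\lambda\in\{r,\tau\}$, $(a,q)=1$ and $g\in C_c^\infty(0,\infty)$. Then
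\begin{multline*}
\sum_m\lambda(m)e\Big(\frac{am}q\Big)g(m)=\frac1q\int\ell_{a,q}(x)g(x)\dd x\\
+\frac{\epsilon_{a,q}}q\sum_{m\ge1}\lambda_q(m)e\Big(\frac{a^*m}q\Big)\int g(x)B_q\Big(\frac{\sqrt{mx}}q\Big)\dd x,
\end{multline*}
plus, if $\lambda=\tau$, the term $\frac4q\sum_{m\ge1}\tau(m)e(\inv am/q)\int g(x)K_0(4\pi\sqrt{mx}/q)\dd x$. Here:
\begin{enumerate}[label=(\roman*)]
\item $\ell_{a,q}(x)$ is a bounded constant or $\log x+2\gamma-2\log q$, and $\epsilon_{a,q}\ll1$;
\item $a\mapsto a^*$ is injective modulo $q$, and $0\le\lambda_q\le\lambda$;
\item $B_q(y)$ is $J_0(2\pi\vartheta_qy)$ or $Y_0(2\pi\vartheta_qy)$ with $\vartheta_q\in\{1,2\}$;
\item $\lambda_q$ and $B_q$ depend on $q$ only through $(q,4)$;
\item for odd $q$, $\epsilon_{a,q}$ is independent of $a$, and $a^*=-\inv a$ if $\lambda=\tau$, $a^*=-\inv{4a}$ if $\lambda=r$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\tau$ this is the classical formula \cite[\S4.5]{IK}, with $\epsilon_{a,q}=-2\pi$, $\lambda_q=\tau$, $B_q(y)=Y_0(4\pi y)$ and $a^*=-\inv a$. For $r$, Poisson summation in $\Z^2$ gives
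\[
\frac\pi{q^2}\sum_{k\in\Z^2}G(a,k_1;q)G(a,k_2;q)\int g(x)J_0\Big(\frac{2\pi|k|\sqrt x}q\Big)\dd x,
\]
where $G(a,k;q)=\sum_{y\bmod q}e((ay^2+ky)/q)$. There are three cases.
\begin{itemize}
\item If $q$ is odd, then $G(a,k;q)=G(a,0;q)e(-\inv{4a}k^2/q)$ and $G(a,0;q)^2=\chi(q)q$.
\item If $4\mid q$, then $G(a,k;q)=0$ for odd $k$, $G(a,2k;q)=G(a,0;q)e(-\inv ak^2/q)$ and $|G(a,0;q)|^2=2q$. So $\vartheta_q=2$ and $a^*=-\inv a$.
\item If $q=2q'$ with $q'$ odd, then $G(a,k;q)$ is $0$ for even $k$ and $2G(2a,k;q')$ for odd $k$. So $\lambda_q$ is $r$ restricted to $m\equiv2\bmod4$, and $a^*=-2\cdot\inv{8a}$, the inverse being taken modulo $q'$.\qedhere
\end{itemize}
\end{proof}

For $\lambda$ and $N$ as in Theorem~\ref{binary}, put
\[
\nu(g)=\sum_{0<m<N}\lambda(m)\lambda(N-m)\,g(m-N/2).
\]

\begin{lemma}[Long intervals]\label{long}
Let $K\ge1$, and let $g$ be smooth and supported in $[-N/4,N/4]$, with $g^{(j)}\ll_j(K/N)^j$ for $j\ge0$. Then
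\[
\nu(g)=\int g(x)\fS_{\lambda,N}(x)\dd x+O\big(K^2N^{3/4+\varepsilon}\big).
\]
\end{lemma}
\begin{proof}
For $\tau$ this is \cite[Theorem~1]{DFI} for the equation $m+m'=N$, with the error term $O(K^{5/4}N^{3/4+\varepsilon})$.

For $r$, write $N=2n$ with $n$ odd, and let $\mathcal O$ be the ring of Hurwitz quaternions. The points of $\Z^4$ of norm $N$ are exactly the products $\mathbf z(1+i)$ with $\mathbf z\in\mathcal O$ of norm $n$. The Hecke operator
\[
T_nf(\mathbf y)=\frac1{24}\sum_{\mathbf z\in\mathcal O,\ |\mathbf z|^2=n}f\big(\mathbf z\mathbf y/\sqrt n\big)
\]
on $L^2(S^3)$ commutes with the Laplacian and multiplies constants by $\sigma_1(n)=r_4(N)/24$. On functions of mean zero its norm is at most $\tau(n)\sqrt n$, by the Jacquet--Langlands correspondence and Deligne's bound (see \cite{LPS}). Sobolev's inequality now gives
\[
\sum_{\mathbf x\in\Z^4,\ |\mathbf x|^2=N}f\big(\mathbf x/\sqrt N\big)=r_4(N)\int_{S^3}f+O\big(N^{1/2+\varepsilon}\|f\|_{C^2}\big),
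\]
with the invariant probability measure on $S^3$. Take $f(\mathbf y)=g(N(y_1^2+y_2^2)-N/2)$, and recall that $y_1^2+y_2^2$ is uniformly distributed in $[0,1]$.
\end{proof}

\section{Algebraic reduction}\label{sec:alg}

\begin{proposition}\label{reduction}
Theorem~\ref{binary} implies Theorem~\ref{mainthm} with $\delta=\delta_0/4$.
\end{proposition}
\begin{proof}
\emph{The identities.} For $a,b\ge1$ we have the Hecke relations
\[
r(ab)=\frac14\sum_{c\mid(a,b)}\mu(c)\chi(c)\,r\Big(\frac ac\Big)r\Big(\frac bc\Big),\qquad
\tau(ab)=\sum_{c\mid(a,b)}\mu(c)\,\tau\Big(\frac ac\Big)\tau\Big(\frac bc\Big).
\]
On the sphere, take $a=n+x_1$ and $b=n-x_1$. Only odd $c$ contribute, and these divide $n$. So the sum in (a) is
\[
\frac14\sum_{c\mid n}\mu(c)\chi(c)\sum_mr(m)r(N-m)\Phi\Big(\frac{m-N/2}{M/c}\Big),\qquad N=\frac{2n}c\equiv2\bmod4.
\]
On the hyperboloid, take $a=(n+x_1)/2$ and $b=(n-x_1)/2$. The equation $x_2^2-x_3^2=4ab$ has $2\tau(ab)$ solutions. So the sum in (b) is
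\[
2\sum_{c\mid n}\mu(c)\sum_m\tau(m)\tau(N-m)\Phi\Big(\frac{m-N/2}{M/(2c)}\Big),\qquad N=\frac nc.
\]

\emph{Error terms.} For $c\le n^{\delta_0/2}$ and large $n$, Theorem~\ref{binary} applies to the inner sums. For $c>n^{\delta_0/2}$, the inner sum and its main term are both $\ll(M/c+1)n^\varepsilon$. The total error is $\ll Mn^{-\delta_0/2+\varepsilon}$.

\emph{Main terms.} In (a), use $r_4(2n/c)=24\sigma_1(n/c)$ and \eqref{hurwitz}. In (b), the density is $\sum_{c\mid n}\mu(c)c^{-1}\fS_{\tau,n/c}(x/2c)$. This equals $\fS_n(x)$, because $\sum_qc_q(N)q^{-z}=\sigma_{1-z}(N)/\zeta(z)$.
\end{proof}

\section{The main term}\label{sec:main}
The rest of the paper proves the following bound.

\begin{proposition}\label{osc}
Let $N^{2/3}/Z\le H\le N^{24/25}$ and $Z/4\le|\xi|H\le Z$. Then
\[
\nu\big(W(x/H)^2e(\xi x)\big)\ll HZ^{-3}.
\]
\end{proposition}

\begin{proposition}\label{deduce}
Proposition~\ref{osc} implies Theorem~\ref{binary}.
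\end{proposition}
\begin{proof}
Put $X_0=N^{19/20}$. If $M\ge X_0$, Lemma~\ref{long} with $K=N/M$ gives the theorem. So let $M<X_0$. The function $\psi(\xi)=W(\xi)-W(2\xi)$ is supported in $\frac14\le|\xi|\le1$, and
\[
1=W(X_0\xi)+\sum_X\psi(X\xi),\qquad X=X_0/2,\ X_0/4,\ \ldots
\]
Inserting this into $\Phi(x/M)=\int M\hat\Phi(M\xi)e(\xi x)\dd\xi$ gives a decomposition $\Phi(x/M)=\phi_0(x)+\sum_X\phi_X(x)$.

\emph{High frequencies.} The terms with $X<MZ^{-1/2}$ are negligible in total, since $\hat\Phi$ decays rapidly. For each of the $O(\log N)$ other $X$, put $H=XZ$. This lies in the range of Proposition~\ref{osc}. Integration by parts gives
\[
\phi_X(x)\ll_A\frac MX\Big(\frac{\max(M,X)}{|x|}\Big)^A,\qquad\text{and}\quad\max(M,X)\le HZ^{-1/2}.
\]
Hence $\phi_X$ may be multiplied by $W(x/H)^2$ at negligible cost, and
\[
\nu(\phi_X)\ll\int M|\hat\Phi(M\xi)\psi(X\xi)|\dd\xi\cdot HZ^{-3}\ll MZ^{-2}.
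\]

\emph{Low frequencies.} We have $\phi_0^{(j)}(x)\ll_{j,A}MX_0^{-1-j}(1+|x|/X_0)^{-A}$. So we may multiply $\phi_0$ by $W(4x/N)$ and apply Lemma~\ref{long} with $K=N^{1/20}$:
\[
\nu(\phi_0)=\int\phi_0(x)\,W(4x/N)\fS_{\lambda,N}(x)\dd x+O\big(MN^{-1/10+\varepsilon}\big).
\]
The $j$-th derivative of $W(4x/N)\fS_{\lambda,N}(x)$ is $\ll N^{\varepsilon-j}$, so its Fourier transform is negligible for $|\xi|\ge1/(2X_0)$. The Fourier transform of $\Phi(x/M)-\phi_0(x)$ is supported there. We may therefore replace $\phi_0(x)$ by $\Phi(x/M)$ in the integral. Finally, $W(4x/N)=1$ for $|x|\le2M$.
\end{proof}

\section{Voronoi summation and the circle method}\label{sec:circle}
Let $H$ and $\xi$ be as in Proposition~\ref{osc}, and put $T=N/H$. Then
\begin{equation}\label{Trange}
N^{1/25}\le T\le Z^2H^{1/2}.
\end{equation}
With $w(x)=W((x-N/2)/H)$ and $F(\theta)=\sum_m\lambda(m)w(m)e(m\theta)$, the quantity in Proposition~\ref{osc} has the same absolute value as
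\[
S=\int_0^1F(\theta+\xi)F(\theta)e(-N\theta)\dd\theta .
\]
We call
\[
P(u,v)=\sum_{m\le L}\alpha_m\,e\big(um+v\sqrt m\big)
\]
\emph{admissible} if $L\lessapprox T$ and $\alpha_m\lessapprox m^{-1/4}$. The letters $Y,Y_1,Y_2$ denote real numbers with absolute value in $[\frac12\sqrt N,2\sqrt N]$.

\begin{lemma}\label{expand}
Let $(a,q)=1$, $q\lessapprox H^{1/2}$ and $Zq^2N(|\beta|+1/H)^2\le L\lessapprox T$. Then
\[
F\Big(\frac aq+\beta\Big)=F^0_{a,q}(\beta)+D_{a,q}(\beta)+O\big(H^{1/2}Z^{-4}\big),
\]
where
\begin{align}
F^0_{a,q}(\beta)&\ll_A\frac{H\log N}q\,(1+H|\beta|)^{-A},\label{F0}\\
D_{a,q}(\beta)&=q^{-1/2}\sum_\pm\epsilon^\pm_{a,q}\int w(x)x^{-1/4}e(\beta x)\,P\Big(\frac{a^*}q,\pm\frac{\vartheta_q\sqrt x}q\Big)\dd x.\label{D}
\end{align}
Here $P$ has length $L$ and coefficients $\alpha_m=\lambda_q(m)m^{-1/4}$. Moreover $\epsilon^\pm_{a,q}\ll1$, and for odd $q$ these numbers do not depend on $a$.
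\end{lemma}
\begin{proof}
Apply Lemma~\ref{voronoi} with $g(x)=w(x)e(\beta x)$. The first term there is $F^0_{a,q}(\beta)$. The argument $y=\sqrt{mx}/q$ is at least $N^{1/60}\sqrt m$, so the $K_0$-term is negligible. For $y\ge1$ we have
\[
B_q(y)=y^{-1/2}\sum_\pm\kappa_\pm(y)e(\pm\vartheta_qy),\qquad\kappa_\pm^{(j)}(y)\ll y^{-j},\quad\kappa_\pm(y)=\kappa_\pm(\infty)+O(1/y).
\]

\emph{Truncation.} Each integration by parts against $e(\pm\vartheta_q\sqrt{mx}/q)$ gains a factor
\[
\ll q\sqrt{N/m}\,(|\beta|+1/H)\le(L/Zm)^{1/2}.
\]
So the terms $m>L$ are negligible.

\emph{The remaining terms.} Replacing $\kappa_\pm(y)$ by $\kappa_\pm(\infty)$ produces \eqref{D}, with an error
\[
\ll\frac Hq\sum_{m\le L}\lambda(m)\Big(\frac q{\sqrt{mN}}\Big)^{3/2}\lessapprox\frac{Hq^{1/2}L^{1/4}}{N^{3/4}}\lessapprox H^{1/2}T^{-1/2}.
\]
By \eqref{Trange} this is $O(H^{1/2}Z^{-4})$.
\end{proof}

Put $R=Z^{-5}H^{1/2}$ and $R'=Z^5H^{1/2}$, so that $RR'=H$.

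\begin{lemma}\label{mean}
Let $P$ be admissible.
\begin{enumerate}[label=(\roman*)]
\item If $H^{-1/2}\lessapprox t_0$, then $\displaystyle\int_0^1\!\int_0^{t_0}|P(u,Yt)|^4\dd t\dd u\lessapprox t_0T$.
\item $\displaystyle\sum_{R<q\le R'}\ \sum_{b\bmod q}\Big|P\Big(\frac bq,\frac Yq\Big)\Big|^4\lessapprox HT$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{(i)} By Minkowski's inequality we may assume that $m$ runs over a dyadic range $(L'/2,L']$ with $L'\lessapprox T$. Majorise the range of $t$ by a Fej\'er kernel. The integral is then $\lessapprox t_0/L'$ times the number of quadruples in this range with
\[
m_1+m_2=m_3+m_4,\qquad\sqrt{m_1}+\sqrt{m_2}-\sqrt{m_3}-\sqrt{m_4}\ll\frac1{|Y|t_0}\lessapprox T^{-1/2}.
\]
Squaring twice gives
\[
|(m_1-m_3)(m_2-m_3)|=|m_1m_2-m_3m_4|\lessapprox L'^{3/2}T^{-1/2}\lessapprox L'.
\]
For each $m_3$ this leaves $\lessapprox L'$ pairs $(m_1,m_2)$. So the integral is $\lessapprox t_0L'$.

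\emph{(ii)} The boxes $[\frac bq,\frac bq+\frac1{R'})\times[\frac1q,\frac1q+\frac1{R'^2})$ are disjoint subsets of $\R/\Z\times[0,2/R]$. Put $G(u,t)=P(u,Yt)$. At the corner of a box, $|G|$ is at most the mean over the box of
\[
|G|+R'^{-1}|\partial_uG|+R'^{-2}|\partial_tG|+R'^{-3}|\partial_u\partial_tG|.
\]
By \eqref{Trange} we have $m\lessapprox R'$ and $|Y|\sqrt m\lessapprox TH^{1/2}\lessapprox R'^2$, so all four terms come from admissible sums. H\"older's inequality and (i) give the bound $\lessapprox R'^3T/R\lessapprox HT$.
\end{proof}

Let $\fM\subset\R/\Z$ be the union of the disjoint arcs $|\theta-a/q|\le1/(qR')$ with $q\le R$ and $(a,q)=1$. Let $\fm$ be its complement.

\begin{lemma}\label{arcs}
We have
\[
\int_\fM|F(\theta+\xi)F(\theta)|\dd\theta\ll HZ^{-4}(\log N)^2,\qquad
\int_\fm|F(\theta+\xi)F(\theta)|^2\dd\theta\lessapprox H^2.
\]
\end{lemma}
\begin{proof}
Let $\xi'\in\{0,\xi\}$.

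\emph{Major arcs.} For $q\le R$ and $|\beta|\le1/(qR')$ we have $|\beta+\xi'|+1/H\le2Z/(qR')$. So Lemma~\ref{expand} applies to $F(a/q+\beta+\xi')$ with $L=4Z^3N/R'^2$, and $L\le4R$ by \eqref{Trange}. Plancherel's theorem in $\beta$, followed by \eqref{ls} in $a^*$, gives
\[
\sum_{q\le R}\ \sums_{a\bmod q}\int_\R|D_{a,q}(\beta)|^2\dd\beta\ll N^\varepsilon\sum_{q\le R}\frac{H(q+L)L^{1/2}}{qN^{1/2}}\ll Z^2R^2=HZ^{-8}.
\]
Thus $F(\theta+\xi')$ differs from $F^0_{a,q}(\beta+\xi')$ by a function of $L^2(\fM)$-norm $\ll H^{1/2}Z^{-4}$. By \eqref{F0}, the function $F^0_{a,q}(\beta+\xi')$ itself has $L^2(\fM)$-norm $\ll H^{1/2}(\log N)^{3/2}$. The product $F^0_{a,q}(\beta+\xi)F^0_{a,q}(\beta)$ is negligible, because $|\xi|H\ge Z/4$. The first bound now follows from Cauchy's inequality.

\emph{Minor arcs.} By Dirichlet's theorem, every $\theta\in\fm$ is of the form $a/q+\beta$ with $(a,q)=1$, $R<q\le R'$ and $|\beta|\le1/H$. So it suffices to prove that
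\begin{equation}\label{fourth}
\sum_{R<q\le R'}\ \sums_{a\bmod q}\Big|F\Big(\frac aq+\beta+\xi'\Big)\Big|^4\lessapprox H^3\qquad(|\beta|\le1/H).
\end{equation}
Apply Lemma~\ref{expand} with $L=4Z^3R'^2N/H^2\lessapprox T$. The term $F^0$ and the error term are $\lessapprox H^{1/2}$, which is acceptable. For the term $D$, fix $(q,4)$, apply H\"older's inequality to the integral in \eqref{D}, and use Lemma~\ref{mean}(ii). This gives $\lessapprox R^{-2}N^{-1}H^4\cdot HT\lessapprox H^3$.
\end{proof}

We now choose the moduli. Let $C_0\ge5$ be an absolute constant such that the integral over $\fm$ in Lemma~\ref{arcs} is $\ll Z^{2C_0-10}H^2$. Put
\[
Q=Z^{C_0}H^{1/2},\qquad\cQ=\big\{p_1p_2:\ \tfrac12\sqrt Q<p_1<p_2\le\sqrt Q,\ \ p_i\text{ prime},\ p_i\nmid2N\big\}.
\]
Only $O(1)$ primes of this size divide $N$. Hence $\cQ\subset(Q/4,Q]$ and
\[
\Lambda:=\sum_{q\in\cQ}\varphi(q)\gg Q^2(\log N)^{-2}.
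\]
For admissible $P$, numbers $|\omega_q|\le1$ and integers $h_q$ coprime to $q$, put
\begin{equation}\label{K}
\cK=\sum_{q\in\cQ}\omega_q\sums_{b\bmod q}e\Big(\frac{h_q\inv b}q\Big)P\Big(\frac bq,\frac{Y_1}q\Big)P\Big(\frac bq,\frac{Y_2}q\Big).
\end{equation}

\begin{proposition}\label{circle}
For some sum $\cK$ of the form \eqref{K} and an absolute constant $C$,
\[
S\ll HZ^{-3}+Z^CH\,\frac{|\cK|}{Q^2T^{1/2}}.
\]
\end{proposition}
\begin{proof}
\emph{Jutila's approximation.} Let $I(\theta)$ be $H/(2\Lambda)$ times the number of reduced fractions $a/q\in\R/\Z$ with $q\in\cQ$ that lie within $1/H$ of $\theta$. Then $I$ has mean $1$. Since the fractions are $Q^{-2}$-spaced, $I\ll(\log N)^2$. For $l\ne0$ we have $\sum_{q\le Q}|c_q(l)|\le Q\tau(|l|)$. So the $l$-th Fourier coefficient of $I$ is $\ll\Lambda^{-1}Q\tau(|l|)\min(1,H/|l|)$, and
\[
\int_0^1|1-I(\theta)|^2\dd\theta\ll HQ^{-2}(\log N)^7=Z^{-2C_0}(\log N)^7.
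\]
Use the first bound for $I$ on $\fM$ and the second on $\fm$. By Lemma~\ref{arcs}, inserting $I(\theta)$ into the integral $S$ changes it by $O(HZ^{-3})$. Hence, for some $|\beta|\le1/H$,
\[
S\ll HZ^{-3}+\frac1\Lambda\bigg|\sum_{q\in\cQ}\ \sums_{a\bmod q}e\Big(-\frac{Na}q\Big)F\Big(\frac aq+\beta+\xi\Big)F\Big(\frac aq+\beta\Big)\bigg|.
\]

\emph{Passing to the dual sums.} Apply Lemma~\ref{expand} with $L=4Z^3Q^2N/H^2\lessapprox T$. As $C_0\ge5$, we have $F^0_{a,q}\ll H^{1/2}Z^{-4}$ for $q\in\cQ$. By \eqref{ls}, each of the two factors $F$ has mean square $\ll HN^\varepsilon$ over the $\Lambda$ fractions. So both factors may be replaced by the corresponding $D_{a,q}$, at the cost $O(HZ^{-3})$.

Insert \eqref{D}, take the two integrals and the two sums over signs outside, and put $b=a^*$. All $q\in\cQ$ are odd. By Lemma~\ref{voronoi}(v), $b$ runs over the reduced residues and $-Na\equiv h_q\inv b\bmod q$, where $h_q\equiv N$ or $N\inv4$. We obtain a sum \eqref{K}, multiplied by a factor
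\[
\ll\frac{H^2}{\Lambda QN^{1/2}}\lessapprox\frac H{Q^2T^{1/2}}.\qedhere
\]
\end{proof}

\section{The error term}\label{sec:err}
Cauchy's inequality and \eqref{ls} give $\cK\lessapprox Q^2T^{1/2}$, which just fails. We improve this by a fixed power, using no property of the coefficients $\alpha_m$ except their size.

\begin{proposition}\label{bilinear}
$\cK\lessapprox Q^{2-1/20000}\,T^{1/2}$.
\end{proposition}

The proof has four steps:
\begin{enumerate}
\item a correlation bound for four Kloosterman fractions (Lemma~\ref{corr});
\item localisation of $\cK$ to small boxes (Lemma~\ref{local});
\item the norm of the matrix attached to a box (Lemma~\ref{norm});
\item summation over the boxes.
\end{enumerate}

\subsection*{Step 1: correlations of Kloosterman fractions}

\begin{lemma}\label{corr}
Let $q_1,\dots,q_4\in\cQ$, one of which is coprime to the other three. Let $(h_i,q_i)=1$, $d_i\in\Z$ and $\alpha\in\R$, and let $I$ consist of at most $Q$ consecutive integers. Then
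\[
\sum_{\substack{b\in I\\(b+d_i,q_i)=1\ (1\le i\le4)}}e\Big(\alpha b+\sum_{i=1}^4\frac{h_i\,\inv{(b+d_i)}}{q_i}\Big)\ll Q^{1-1/512}.
\]
\end{lemma}
\begin{proof}
\emph{Factorisation.} Let $q_1$ be the distinguished modulus, and let $p\mid q_1$ be prime. Factor each fraction by the Chinese remainder theorem. Drop the coprimality conditions, setting $\inv0=0$ modulo each prime; this changes the sum by $O(\sqrt Q)$. The summand becomes
\[
f(b)=1_I(b)\,e(\alpha b)\,e\Big(\frac{h\,\inv{(b+d_1)}}p\Big)\prod_{j=1}^kf_j(b).
\]
Here $p\nmid h$ and $1\le k\le7$, and each $f_j$ has absolute value $1$ and is periodic modulo a prime $p_j\le\sqrt Q$ with $p_j\ne p$.

\emph{Differencing.} For a function $f$ with $|f|\le1$, supported on at most $Q$ consecutive integers, write $\langle f\rangle=Q^{-1}|\sum_bf(b)|$. Average over $\lfloor\sqrt Q/2\rfloor$ shifts by multiples of $p_j$ and apply Cauchy's inequality. This gives
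\[
\langle f\rangle^2\ll Q^{-1/2}+\max_{1\le l<\sqrt Q/2}\big\langle f(\cdot+lp_j)\bar f\big\rangle .
\]
The operation removes the $p_j$-periodic factor and turns $e(\alpha b)$ into a constant. It preserves the period and the absolute value of each other periodic factor. Apply it for $j=1,\dots,k$. We obtain shifts $s_j=l_jp_j\not\equiv0\bmod p$ and an interval $I'\subset I$ such that
\[
\langle f\rangle^{2^k}\ll Q^{-1/2}+\frac1Q\bigg|\sum_{b\in I'}e\Big(\frac hp\sum_{z\bmod p}a_z\,\inv{(b+d_1+z)}\Big)\bigg|,
\]
where
\[
\sum_{z\bmod p}a_zX^z=\prod_{j=1}^k(X^{s_j}-1)\quad\text{in }\F_p[X]/(X^p-1).
\]

\emph{Weil's bound.} In $\F_p[X]$ we have $X^p-1=(X-1)^p$, while each $X^{s_j}-1$ has a simple zero at $1$. Since $k<p$, not all $a_z$ vanish, and at most $2^k$ are non-zero. By \eqref{weil} the sum over a full period is $O(\sqrt p)$. So the sum over $I'$ is $\ll Qp^{-1/2}+p\ll Q^{3/4}$, and $\langle f\rangle\ll Q^{-1/(4\cdot2^7)}$.
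\end{proof}

\subsection*{Step 2: localisation}
Put
\[
\rho=Q^{1/10000},\qquad U=\rho^4,\qquad V=\rho^3,\qquad\Delta_1=\frac UQ,\qquad\Delta_2=\frac V{Q^2},\qquad L_0=\frac T{\rho^2}.
\]
By \eqref{Trange} we have $L\lessapprox Q$. Cauchy's inequality and \eqref{ls} then show that the terms $m\le L_0$, in either factor $P$ of \eqref{K}, contribute
\begin{equation}\label{small}
\lessapprox Q^2T^{1/4}L_0^{1/4}=Q^2T^{1/2}\rho^{-1/2}.
\end{equation}
So we may assume that $\alpha_m=0$ for $m\le L_0$. Cover $(L_0,L]$ by the blocks
\[
I_j=(m_j,m_{j+1}],\qquad m_j=L_0+j/\Delta_1,\qquad0\le j<J,\qquad J\lessapprox U.
\]

For $0\le u\le1$ and $0\le t\le t_0:=4/Q$, the \emph{box} at $(u,t)$ is the set of pairs $(b,q)$ with $q\in\cQ$, $b\in\Z$, $(b,q)=1$ and
\[
y:=\frac bq-u\in[0,\Delta_1),\qquad z:=\frac1q-t\in[0,\Delta_2).
\]
Let $\cQ_t$ be the set of $q\in\cQ$ satisfying the second condition. Two of its elements differ by at most $V<\frac12\sqrt Q$. Hence $|\cQ_t|\le V+1$, and \emph{distinct elements of $\cQ_t$ are coprime}.

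For integers $k,k'\ge0$, define $J\times J$ matrices $A(u,t)=\sum_{q\in\cQ_t}A_q$ by
\begin{multline*}
A_q(j,j')=\omega_q\Big(\frac z{\Delta_2}\Big)^{k'}e\big((Y_1\sqrt{m_j}+Y_2\sqrt{m_{j'}})z\big)\\
\times\sum_be\Big(\frac{h_q\inv b}q\Big)\Big(\frac y{\Delta_1}\Big)^ke\big((m_j+m_{j'})y\big),
\end{multline*}
where $(b,q)$ runs over the box. We write $\|\cdot\|$ for the operator norm and $|\cdot|$ for the Euclidean norm.

\begin{lemma}\label{local}
We have
\[
\cK\ll\frac1{\Delta_1\Delta_2}\sup\int_0^{t_0}\!\!\int_0^1\|A(u,t)\|\,|G^{(1)}(u,t)|\,|G^{(2)}(u,t)|\dd u\dd t.
\]
The supremum is over $k,k'\ge0$ and over the vectors $G^{(i)}$ with components
\[
G_j^{(i)}(u,t)=\sum_{m\in I_j}\alpha^{(i)}_m\,e\big(um+Y_it\sqrt m\big),\qquad|\alpha_m^{(i)}|\le|\alpha_m|,
\]
the coefficients $\alpha_m^{(i)}$ being independent of $(u,t)$.
\end{lemma}
\begin{proof}
Each term of \eqref{K} is periodic in $b$, and is counted with total measure $\Delta_1\Delta_2$ as $(u,t)$ varies. So $\Delta_1\Delta_2\cK$ is the integral over $(u,t)$ of the sum over the box at $(u,t)$.

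For $(b,q)$ in the box and $m\in I_j$, we have
\begin{multline*}
e\Big(\frac{bm+Y_i\sqrt m}q\Big)=e\big(um+Y_it\sqrt m\big)\,e\big(m_jy+Y_i\sqrt{m_j}\,z\big)\\
\times e\Big(\eta_m\frac y{\Delta_1}\Big)\,e\Big(\eta'_m\frac z{\Delta_2}\Big),
\end{multline*}
where $\eta_m=(m-m_j)\Delta_1$ and $\eta_m'=Y_i\Delta_2(\sqrt m-\sqrt{m_j})$. Clearly $|\eta_m|\le1$, and
\[
|\eta_m'|\le\frac{\sqrt N\,\Delta_2}{\Delta_1\sqrt{L_0}}=\frac{H^{1/2}}Q\cdot\frac{V\rho}U\le1.
\]
Expand the last two exponentials into Taylor series, for $i=1,2$, and absorb the powers of $\eta_m$ and $\eta_m'$ into $\alpha_m$. The sum over the box becomes a linear combination of forms $\sum_{j,j'}A(j,j')G_j^{(1)}G_{j'}^{(2)}$. The coefficients are constants whose absolute values sum to $e^{8\pi}$.
\end{proof}

\subsection*{Step 3: the norm of the local matrix}
The large sieve gives $\|A\|\lessapprox UV$. On average we gain $\rho^{1/2}$.

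\begin{lemma}\label{norm}
Uniformly in $t$, $k$ and $k'$,
\[
\int_0^1\|A(u,t)\|^4\dd u\lessapprox(UV)^4\rho^{-2}.
\]
\end{lemma}
\begin{proof}
We have
\[
\|A\|^4\le\Tr(AA^*AA^*)=\sum_{q_1,\dots,q_4\in\cQ_t}\Tr\big(A_{q_1}A_{q_2}^*A_{q_3}A_{q_4}^*\big).
\]

\emph{Quadruples in which each modulus is repeated.} There are $O(V^2)$ of these. For fixed $q$, the points $y/\Delta_1$ lie in $[0,1)$ and are $1/U$-spaced, and $e(m_jy)=e(L_0y)e(jy/\Delta_1)$. Apply Cauchy's inequality in $b$, and then \eqref{ls} to each half of $[0,1)$. This gives $\|A_q\|\ll J+U\lessapprox U$. Each trace is at most $J\prod_i\|A_{q_i}\|$, so these quadruples contribute $\lessapprox V^2U^5$.

\emph{The other quadruples.} There are $O(V^4)$ of these, and in each of them one modulus is coprime to the other three. Expand the trace as a sum over $J^4$ quadruples of indices and over $b_1,\dots,b_4$. Put
\[
u=\frac{b+v}{q_1},\qquad b_i=b+d_i,\qquad\text{with integers }0\le b<q_1\text{ and }0\le v<1.
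\]
Then $\int_0^1\dd u=q_1^{-1}\int_0^1\dd v\sum_b$, and
\[
y_i=\frac{b_i}{q_i}-u=b\Big(\frac1{q_i}-\frac1{q_1}\Big)+\frac{d_i}{q_i}-\frac v{q_1}.
\]
Since $0\le y_i<\Delta_1$ and $|q_i-q_1|\le V$, only $d_i\ll U$ occur. Fix $v$, the four indices and $d_1,\dots,d_4$. Each $y_i$ is then an affine function of $b$. Therefore:
\begin{itemize}
\item the conditions $0\le y_i<\Delta_1$ confine $b$ to an interval;
\item the factors $e(\pm(m_j+m_{j'})y_i)$ combine to a constant times $e(\alpha b)$;
\item the factors $(y_i/\Delta_1)^k$ are monotone with values in $[0,1]$, so their product has total variation at most $4$.
\end{itemize}
The only other factors depending on $b$ are the $e(\pm h_{q_i}\inv{(b+d_i)}/q_i)$. By partial summation and Lemma~\ref{corr}, the sum over $b$ is $\ll Q^{1-1/512}$. Hence the integral of the trace over $u$ is $\ll J^4U^4Q^{-1/512}$.

\emph{Total.} We obtain
\[
\int_0^1\|A\|^4\dd u\lessapprox V^2U^5+V^4U^8Q^{-1/512}=(UV)^4\big(\rho^{-2}+\rho^{16}Q^{-1/512}\big),
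\]
and $\rho^{18}\le Q^{1/512}$.
\end{proof}

\subsection*{Step 4: summation over the boxes}
\begin{proof}[Proof of Proposition~\ref{bilinear}]
The quantity $|G^{(i)}|^2$ is the mean of $|\sum_j\pm G_j^{(i)}|^2$ over all choices of signs. So $|G^{(i)}|^4$ is at most the mean of $|\sum_j\pm G_j^{(i)}|^4$. Each of these signed sums is an admissible sum evaluated at $(u,Y_it)$. By Lemma~\ref{mean}(i),
\[
\int_0^{t_0}\!\!\int_0^1|G^{(i)}|^4\dd u\dd t\lessapprox t_0T.
\]
Lemmas~\ref{local} and~\ref{norm} and H\"older's inequality now give
\[
\cK\lessapprox\frac1{\Delta_1\Delta_2}\cdot t_0\cdot UV\rho^{-1/2}\cdot T^{1/2}\ll Q^2T^{1/2}\rho^{-1/2}.
\]
This matches \eqref{small}, and $\rho^{1/2}=Q^{1/20000}$.
\end{proof}

\section{Proof of Theorems~\ref{mainthm} and~\ref{binary}}\label{sec:proof}
We have $Q\ge N^{1/3}$. Propositions~\ref{circle} and~\ref{bilinear} therefore give
\[
S\ll HZ^{-3}+Z^CHN^{-1/60000}
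\]
with an absolute constant $C$. By the choice of $\delta_0$ in Section~\ref{sec:not}, this is $\ll HZ^{-3}$. That proves Proposition~\ref{osc}. Theorem~\ref{binary} follows by Proposition~\ref{deduce}, and Theorem~\ref{mainthm} by Proposition~\ref{reduction}.\qed

\section{Remarks on further improvements}\label{sec:rem}
\begin{enumerate}[leftmargin=*]
\item \emph{Why $2/3$ is critical.} The dual sums have length about $T=N/H$ and the moduli have size about $H^{1/2}$. These agree at $H=N^{2/3}$. For smaller $H$ the number $J$ of blocks exceeds $U$ by the factor $T/H^{1/2}$, and the gain in Lemma~\ref{norm} has to pay for this. That gain comes from seven rounds of differencing in Lemma~\ref{corr}. We have made no attempt to optimise it.

\item \emph{Small $x_3$ on the hyperboloid (open).} For the sum $\sum_x\Phi(x/M)r(n^2+x^2)$ of \cite{B26}, the factorisation $n^2+x^2=(n+ix)(n-ix)$ lives in $\Z[i]$. The product of two sums in \eqref{K} is then replaced by one sum over Gaussian integers. Its frequencies fill a two-dimensional region, so there is no matrix to which Lemma~\ref{norm} could be applied. We cannot pass $n^{2/3}$ in that problem for every $n$.

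\item \emph{The true range (heuristic, not proved).} Square-root cancellation would give an error term $O(M^{1/2}n^\varepsilon)$ in Theorem~\ref{mainthm}, and hence an asymptotic formula for all $M\ge n^\varepsilon$. An argument that uses only the size of the dual coefficients, as ours does, should not reach below $M=n^{1/2}$. At that point the dual sums become as long as the original ones.
\end{enumerate}

\end{document}
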